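\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\FU}{FU}
\DeclareMathOperator{\tow}{tow}

\begin{document}

\title{The finite Hindman theorem with many colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H(m,r)$ be the least $N$ such that every $r$-colouring of the non-empty subsets of $\{1,\dots,N\}$ admits non-empty sets $X_1,\dots,X_m$, with $\max X_i<\min X_{i+1}$, all of whose non-empty unions have the same colour. We prove that $H(m+1,r)\leq 2^{2^{3rH(m,r)}}$ for $m,r\geq 2$. It follows that $H(m,r)$ is at most a tower of $2m-4$ twos with $(2r)^{r+1}$ on top, so that for each fixed $m$ it is bounded by an elementary function of $r$.

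The bound previously available, from Taylor's disjoint unions theorem and Ramsey's theorem, is a tower whose height is itself a tower of height about $2r(m-1)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the finite form of Hindman's theorem \cite{hin}. A \textbf{block} is a non-empty finite subset of $\N$, and $\cF(N)$ denotes the set of blocks contained in $[N]:=\{1,\dots,N\}$. For $X,Y\subset\N$ we write $X<Y$ if every element of $X$ is smaller than every element of $Y$. A \textbf{block sequence} of length $m$ is a sequence of blocks $X_1<\dots<X_m$. Given such a sequence we put
\begin{equation*}
X_\omega:=\bigcup_{i\in\omega}X_i \text{ for }\omega\subset[m], \quad\text{and}\quad \FU(X_1,\dots,X_m):=\{X_\omega:\emptyset\neq\omega\subset[m]\}.
\end{equation*}
The \textbf{Hindman number} $H(m,r)$ is the least $N$ such that every $\chi:\cF(N)\rightarrow[r]$ is constant on $\FU(X_1,\dots,X_m)$ for some block sequence $X_1<\dots<X_m$ in $[N]$.

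For $m=2$ good bounds are classical. Give the pair $u<v$ from $\{0,\dots,N\}$ the colour $\chi(\{u+1,\dots,v\})$. A monochromatic triangle then supplies the two blocks, and the bound of Greenwood and Gleason \cite{gregle} for the Ramsey number of the triangle shows that
\begin{equation}\label{eqn.base}
H(2,r)\leq\lfloor er!\rfloor.
\end{equation}
In the other direction, colouring a block according to its size shows that $H(2,r)$ is larger than the $r$th Schur number, which is at least exponential in $r$ \cite{sch}.

For $m\geq3$ the usual arguments give towers whose height grows with the number of colours. This leaves the problem of whether $H(m,r)$, for fixed $m$, is bounded by a fixed number of iterated exponentials in $r$. To our knowledge this was open already for $m=3$, and we answer it for every $m$. Write $\tow_0(x):=x$ and $\tow_{h+1}(x):=2^{\tow_h(x)}$.

\begin{theorem}\label{thm.main}
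Suppose that $m,r\geq2$ are integers. Then
\begin{equation}\label{eqn.rec}
H(m+1,r)\leq 2^{2^{3rH(m,r)}},
\end{equation}
and consequently
\begin{equation*}
H(m,r)\leq\tow_{2m-4}\left((2r)^{r+1}\right).
\end{equation*}
\end{theorem}

In particular $H(3,r)$ is at most triply exponential in $O(r\log r)$. The height of our tower still depends on $m$, and we do not decide whether it has to.

Because the blocks are ordered, the theorem can be applied to products in any semigroup, commutative or not. Here is one instance. For elements $x_1,\dots,x_m$ of a group and $\omega\subset[m]$, let $x_\omega$ be the product of the $x_i$ with $i\in\omega$, taken in increasing order of $i$.

\begin{corollary}\label{cor.group}
Suppose that $m,r\geq2$ and that $G$ is a finite group coloured with $r$ colours. Then the proportion of $x\in G^m$ for which the products $x_\omega$ with $\emptyset\neq\omega\subset[m]$ all have the same colour is at least $(m+1)^{-\tow_{2m-4}((2r)^{r+1})}$.
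\end{corollary}

The proof of (\ref{eqn.rec}) is self-contained, but its ingredients have precedents. As in Schur's argument \cite{sch}, we run an iteration which deals with one more colour at each step. Each colour is followed on a translate of its own, a device used in arithmetic colouring problems by Shkredov \cite[Theorem 24]{shk}, Chapman and Prendiville \cite{chapre}, and Sanders \cite{san}. The counting is a version of Szemer\'edi's cube lemma \cite{sze}.

Two things make the bound possible. First, the iteration passes from one dense family of blocks to another, at polynomial cost in the density, and never restricts to the unions of a shorter block sequence. The inductive hypothesis is therefore used once, however many colours there are. Secondly, although there is no invariant measure on blocks, we construct measures for which dense families contain many \emph{ordered} cubes, and for which every side of a random cube ends in a fresh sample from a measure of the same kind.

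\subsection*{Existing bounds on the Hindman numbers}
Let $U(m,r)$ be defined in the same way as $H(m,r)$, except that the sets $X_i$ need only be pairwise disjoint. Taylor \cite{tay} showed that $U(m,r)$ is at most a tower of height $2r(m-1)$. One can pass from $U$ to $H$ by using Ramsey's theorem to make the colour of each set of size at most $U(m,r)$ depend only on its size. With the bounds of Erd\H{o}s and Rado \cite{erdrad} this gives a tower of height about $U(m,r)$, and so a bound in the class $\mathcal{E}^4$ of the Grzegorczyk hierarchy; see \cite[Proposition 2.19]{dodkan} and \cite[\S2]{tyr}. This is the estimate used by Mohsenipour and Shelah in \cite{mohshe}. Since $U(m,r)\leq H(m,r)$, Theorem \ref{thm.main} also removes $r$ from the height of Taylor's tower.

More is known about the commutative consequences of these theorems. For monochromatic $m$-dimensional subspaces of $\F_2^n$, Frederickson and Yepremyan \cite{freyep} reduced the height of the tower to $(r-1)(m-1)+1$. For Folkman's theorem on finite sums in the integers, Sanders \cite{san} obtained the bound $\exp(\exp(r^{O_m(1)}))$. That argument rests on Gowers' local inverse theorem for the uniformity norms on cyclic groups, and it does not bound $U(m,r)$ or $H(m,r)$.

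\subsection*{Variable conventions}
Throughout, $r$ is the number of colours and $c$ is a colour. The letter $D$ is the length of an auxiliary block sequence, and $q:=2^D$. Intervals of $\N$ are denoted by $I$ and $J$, and families of blocks or of tuples by calligraphic letters. The sets called $P$ and $Q$ may be empty, in which case a relation such as $P<I$ holds vacuously. We put $[0]:=\emptyset$, and $\subset$ allows equality. All probability measures are finitely supported.

\section{Setup and tools}\label{sec.tools}

In \S\ref{ssec.match} we reduce the results of the introduction to Theorem \ref{thm.match}. In \S\ref{ssec.random} we define the measures with which that theorem is proved, and in \S\ref{ssec.props} we establish the two properties of them that we need.

\subsection{Matched sequences}\label{ssec.match}
Suppose that $\chi:\cF(N)\rightarrow[r]$. We say that a block sequence $X_1<\dots<X_D$ in $[N]$ is \textbf{matched} if, for every colour $c$ taken by $\chi$ on $\FU(X_1,\dots,X_D)$, there is a block $Z<X_1$ such that
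\begin{equation*}
\chi(Z\cup X_\omega)=c \text{ for all }\omega\subset[D].
\end{equation*}
The case $\omega=\emptyset$ is included, so $Z$ itself has colour $c$.

This is a finite relative of the full matches in Towsner's proof \cite{tow} of Hindman's theorem, which builds on that of Baumgartner \cite{bau}. There the matching block may depend on $\omega$, whereas here one block serves for all $\omega$.

\begin{theorem}\label{thm.match}
Suppose that $D,r\geq2$ and $N\geq2^{2^{3Dr}}$ are integers. Then every $\chi:\cF(N)\rightarrow[r]$ has a matched block sequence of length $D$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm.main} given Theorem \ref{thm.match}]
By (\ref{eqn.base}) and induction we may suppose that $D:=H(m,r)$ is finite; note that $D\geq m\geq2$. Put $N:=2^{2^{3Dr}}$, suppose that $\chi:\cF(N)\rightarrow[r]$, and let $X_1<\dots<X_D$ be matched.

Apply the definition of $H(m,r)$ to the colouring $\omega\mapsto\chi(X_\omega)$ of $\cF(D)$. This gives blocks $\omega_1<\dots<\omega_m$ in $[D]$ such that, writing $Y_i:=X_{\omega_i}$, every member of $\FU(Y_1,\dots,Y_m)$ has the same colour $c$. Let $Z<X_1$ be a block with $\chi(Z\cup X_\omega)=c$ for all $\omega\subset[D]$. Then $Z<Y_1<\dots<Y_m$, and every member of $\FU(Z,Y_1,\dots,Y_m)$ has colour $c$. This proves (\ref{eqn.rec}).

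Since $4r\leq2^{2^{3rH(m,r)}}$, it follows from (\ref{eqn.rec}) that
\begin{equation*}
4rH(m+1,r)\leq2^{2^{3rH(m,r)+1}}\leq\tow_2(4rH(m,r)).
\end{equation*}
By (\ref{eqn.base}) and the inequality $r!\leq r^{r-1}$ we also have $4rH(2,r)\leq12r^r\leq(2r)^{r+1}$. Hence $4rH(m,r)\leq\tow_{2m-4}((2r)^{r+1})$ by induction on $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.group} given Theorem \ref{thm.main}]
Let $\beta$ be the proportion in question and put $N:=H(m,r)$. Choose $g\in G^N$ uniformly at random, and give $X\in\cF(N)$ the colour of $g_X$. If $X<Y$ then $g_{X\cup Y}=g_Xg_Y$. So, whatever $g$ is, there is a block sequence $X_1<\dots<X_m$ in $[N]$ such that $(g_{X_1},\dots,g_{X_m})$ is one of the tuples counted by $\beta$. For each fixed block sequence this tuple is uniformly distributed on $G^m$, and there are at most $(m+1)^N$ block sequences. The union bound gives $1\leq(m+1)^N\beta$, and Theorem \ref{thm.main} completes the proof.
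\end{proof}

\subsection{Random blocks and random cubes}\label{ssec.random}
Fix an integer $L\geq2$. An interval $I\subset\N$ has \textbf{height} $h$ if $|I|=L^h$, where $h\geq0$ is an integer. If $h\geq1$ then we write $I_1<\dots<I_L$ for the intervals of height $h-1$ which partition $I$.

We define a probability measure $\mu_I$ on the blocks contained in $I$ by recursion on the height. If $I$ has height $0$ then $\mu_I$ is the point mass at the block $I$. Otherwise, independently choose $w\in[L]$ uniformly and $A_i$ with law $\mu_{I_i}$ for each $i\in[L]$, and let $\mu_I$ be the law of
\begin{equation*}
A_1\cup\dots\cup A_w.
\end{equation*}
A single step of this recursion chooses a random word of uniformly random length, as in the Furstenberg--Weiss measure on a tree (see \cite{furwei,dodkantyr}).

Next, for $I$ of height $h$ and $0\leq D\leq h$, we define a probability measure $\nu_{I,D}$ on tuples $(A,X_1,\dots,X_D)$ by recursion on $D$. Put $\nu_{I,0}:=\mu_I$. For $D\geq1$ a sample from $\nu_{I,D}$ is produced as follows.
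\begin{enumerate}
\item Choose $(u,v)$ uniformly from the pairs with $1\leq u<v\leq L$.
\item Given $(u,v)$, independently choose $(A',X_1,\dots,X_{D-1})$ with law $\nu_{I_u,D-1}$, and $A_i$ with law $\mu_{I_i}$ for each $i\in[L]\setminus\{u\}$.
\item Put
\begin{equation}\label{eqn.cube}
A:=A_1\cup\dots\cup A_{u-1}\cup A' \quad\text{and}\quad X_D:=A_{u+1}\cup\dots\cup A_v.
\end{equation}
\end{enumerate}
By induction on $D$, every tuple in the support of $\nu_{I,D}$ consists of blocks in $I$ with
\begin{equation}\label{eqn.order}
A<X_1<\dots<X_D.
\end{equation}
We think of such a tuple as a cube with base $A$, sides $X_1,\dots,X_D$, and vertices $A\cup X_\omega$ for $\omega\subset[D]$.

\subsection{Counting and conditioning}\label{ssec.props}
Our first lemma says that a dense family contains many cubes.

\begin{lemma}[Counting]\label{lem.count}
Suppose that $I$ has height at least $D$, where $D\geq0$, and that $\cA$ is a family of blocks with $\mu_I(\cA)=\alpha$. Then
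\begin{equation*}
\nu_{I,D}\left(\{(A,X_1,\dots,X_D):A\cup X_\omega\in\cA\text{ for all }\omega\subset[D]\}\right)\geq\alpha^{2^D}-\frac{2^D-1}{L}.
\end{equation*}
\end{lemma}

\begin{proof}
We use induction on $D$. The case $D=0$ is the definition of $\nu_{I,0}$, so suppose that $D\geq1$.

Let $(u,v),A_1,\dots,A_L$ be independent, with $(u,v)$ uniform on the pairs $1\leq u<v\leq L$ and $A_i$ having law $\mu_{I_i}$. For $w\in[L]$ put $f_w:=1_{\cA}(A_1\cup\dots\cup A_w)$, and let $S:=\sum_{w=1}^Lf_w$. The definition of $\mu_I$ tells us that $\E S=L\alpha$. Since $f_w^2=f_w$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eqn.cs}
\E f_uf_v=\frac{\E S^2-\E S}{L(L-1)}\geq\frac{L\alpha^2-\alpha}{L-1}=\alpha^2-\frac{\alpha(1-\alpha)}{L-1}\geq\alpha^2-\frac1L.
\end{equation}

Now condition on $(u,v)$ and on the $A_i$ with $i\neq u$. This determines the sets $P:=A_1\cup\dots\cup A_{u-1}$ and $X_D:=A_{u+1}\cup\dots\cup A_v$, and hence the family
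\begin{equation*}
\cA':=\{B:\emptyset\neq B\subset I_u,\ P\cup B\in\cA\text{ and }P\cup B\cup X_D\in\cA\}.
\end{equation*}
Put $\rho:=\mu_{I_u}(\cA')$. Then $\rho$ is the conditional expectation of $f_uf_v$, so $\E\rho\geq\alpha^2-L^{-1}$ by (\ref{eqn.cs}).

To complete a sample from $\nu_{I,D}$, choose $(A',X_1,\dots,X_{D-1})$ with law $\nu_{I_u,D-1}$ and put $A:=P\cup A'$. We have $A\cup X_\omega\in\cA$ for all $\omega\subset[D]$ exactly when $A'\cup X_\omega\in\cA'$ for all $\omega\subset[D-1]$. Writing $n:=2^{D-1}$, the inductive hypothesis shows that the conditional probability of this is at least $\rho^n-(n-1)/L$. The function $x\mapsto x^n$ is convex, increasing and $n$-Lipschitz on $[0,1]$, so the unconditional probability is at least
\begin{equation*}
\E\rho^n-\frac{n-1}{L}\geq(\E\rho)^n-\frac{n-1}{L}\geq\alpha^{2n}-\frac nL-\frac{n-1}{L},
\end{equation*}
as required.
\end{proof}

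The second lemma is what allows us to iterate. Each side of a random cube ends in a piece which has law $\mu_J$ for some interval $J$, even after everything else in the cube has been fixed.

\begin{lemma}[Conditioning]\label{lem.cond}
Suppose that $I$ has height $h$, that $1\leq j\leq D\leq h$, and that $\cE$ is a set of $(D+1)$-tuples of blocks. Then there is an interval $J\subset I$ of height $h-(D-j+1)$, and there are subsets $A$, $Q$ and $X_i$ (for $i\in[D]\setminus\{j\}$) of $I$, such that
\begin{equation}\label{eqn.left}
A\cup X_1\cup\dots\cup X_{j-1}\cup Q<J
\end{equation}
and
\begin{equation*}
\mu_J\left(\{B:(A,X_1,\dots,X_{j-1},Q\cup B,X_{j+1},\dots,X_D)\in\cE\}\right)\geq\nu_{I,D}(\cE).
\end{equation*}
\end{lemma}

\begin{proof}
We use induction on $D-j$, with the notation from the definition of $\nu_{I,D}$.

Suppose that $j=D$. By averaging we may fix $(u,v)$, the tuple $(A',X_1,\dots,X_{D-1})$, and the $A_i$ with $i\notin\{u,v\}$, in such a way that the conditional probability of $\cE$ is at least $\nu_{I,D}(\cE)$. The only variable left is $A_v$, which has law $\mu_{I_v}$ and which by (\ref{eqn.cube}) appears only in $X_D$. Take $J:=I_v$ and $Q:=A_{u+1}\cup\dots\cup A_{v-1}$. Then $J$ has height $h-1$ and $X_D=Q\cup A_v$. All the sets on the left of (\ref{eqn.left}) lie in $I_1\cup\dots\cup I_{v-1}$, so (\ref{eqn.left}) holds.

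Suppose that $j<D$. This time fix $(u,v)$ and the $A_i$ with $i\neq u$ so that the conditional probability of $\cE$ is at least $\nu_{I,D}(\cE)$. Then $P:=A_1\cup\dots\cup A_{u-1}$ and $X_D$ are fixed, and the set
\begin{equation*}
\cE':=\{(A',X_1,\dots,X_{D-1}):(P\cup A',X_1,\dots,X_{D-1},X_D)\in\cE\}
\end{equation*}
has $\nu_{I_u,D-1}(\cE')\geq\nu_{I,D}(\cE)$. The inductive hypothesis, applied to $I_u$, $j$, $D-1$ and $\cE'$, gives an interval $J\subset I_u$ of height $(h-1)-(D-j)$, together with sets $A'$, $Q$ and $X_i$ for $i\in[D-1]\setminus\{j\}$. Put $A:=P\cup A'$. Since $P<I_u$ we have $P<J$, and both conclusions follow.
\end{proof}

\section{An example}

Before proving Theorem \ref{thm.match} we run the iteration in a finite group $G$, where one measure does for every step. Nothing in this section is used later.

Suppose that $\chi:G\rightarrow[r]$. Call $x\in G^D$ matched if, for every colour $c$ of a product $x_\omega$ with $\omega\neq\emptyset$, there is $z\in G$ with $\chi(zx_\tau)=c$ for all $\tau\subset[D]$. We shall see that a proportion at least $(2qr)^{-2q^r}$ of all $x\in G^D$ are matched.

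At each stage we have a set $\Sigma$ of colours, elements $p_c\in G$ for $c\in\Sigma$, and a set $S\subset G$ of density at least $\delta$, such that
\begin{equation*}
\chi(p_cs)=c \text{ for all }s\in S\text{ and }c\in\Sigma.
\end{equation*}
Thus the one set $S$ has a translate inside each colour class from $\Sigma$. We begin with $\Sigma=\emptyset$, $S=G$ and $\delta=1$.

The average over $y\in G$ of the density of $S\cap Sy^{-1}$ is at least $\delta^2$. By induction on $D$ and convexity, a proportion at least $\delta^q$ of the pairs $(a,x)\in G\times G^D$ have $ax_\tau\in S$ for all $\tau\subset[D]$. If such a pair has $\chi(x_\omega)\in\Sigma$ for every non-empty $\omega$, then $x$ is matched by the elements $p_ca$. We stop if this happens for at least half of these pairs.

Otherwise there are a colour $c^*\notin\Sigma$ and a non-empty $\omega$ such that a proportion at least $\delta^q/(2qr)$ of all pairs $(a,x)$ have $\chi(x_\omega)=c^*$ as well as $ax_\tau\in S$ for all $\tau$. Put $j:=\max\omega$. Fix $a$ and the $x_i$ with $i\neq j$ so that the set $S'$ of $x_j$ completing them to such a pair has density at least $\delta^q/(2qr)$. For $s\in S'$ we have $as\in S$, and so
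\begin{equation*}
\chi(x_{\omega\setminus\{j\}}s)=c^* \quad\text{and}\quad \chi(p_cas)=c\text{ for all }c\in\Sigma.
\end{equation*}
We may therefore continue with $S'$ and $\Sigma\cup\{c^*\}$. This can happen at most $r$ times, and the stated proportion follows.

Two facts about the uniform measure were used: dense sets contain many cubes, and each side of a random cube is again uniformly distributed when the rest of the cube is fixed. Lemmas \ref{lem.count} and \ref{lem.cond} are their replacements for blocks. The price is that each step moves us to a smaller interval, but it lowers the height by at most $D$.

\section{The proof}

Fix integers $D,r,L\geq2$ and a colouring $\chi:\cF(N)\rightarrow[r]$, and recall that $q=2^D$. Suppose that $h\geq0$ is an integer and $\delta\in(0,1]$. We say that $\Sigma\subset[r]$ is \textbf{$(h,\delta)$-realised} if there are an interval $I\subset[N]$ of height at least $h$, and sets $P_c\subset[N]$ with $P_c<I$ for $c\in\Sigma$, such that the family
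\begin{equation}\label{eqn.family}
\cA:=\{B:\emptyset\neq B\subset I\text{ and }\chi(P_c\cup B)=c\text{ for all }c\in\Sigma\}
\end{equation}
has $\mu_I(\cA)\geq\delta$.

\begin{lemma}[Iteration Lemma]\label{lem.it}
Suppose that $\Sigma\subset[r]$ is $(h,\delta)$-realised, where $h\geq D$ and $L\geq2q\delta^{-q}$. Then at least one of the following holds.
\begin{enumerate}
\item\label{cs.done} There is a matched block sequence of length $D$.
\item\label{cs.more} There is $c^*\in[r]\setminus\Sigma$ such that $\Sigma\cup\{c^*\}$ is $(h-D,\delta^q/(2qr))$-realised.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$, the sets $P_c$, and $\cA$ be as in the definition. Let $\cE$ be the set of tuples $(A,X_1,\dots,X_D)$ in the support of $\nu_{I,D}$ for which
\begin{equation}\label{eqn.inside}
A\cup X_\tau\in\cA\text{ for all }\tau\subset[D].
\end{equation}
By Lemma \ref{lem.count} and the hypothesis on $L$,
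\begin{equation*}
\nu_{I,D}(\cE)\geq\delta^q-\frac qL\geq\frac12\delta^q.
\end{equation*}

Suppose first that some $(A,X_1,\dots,X_D)\in\cE$ has $\chi(X_\omega)\in\Sigma$ for every non-empty $\omega\subset[D]$. For $c\in\Sigma$ put $Z_c:=P_c\cup A$. This is a block, and $Z_c<X_1$ by (\ref{eqn.order}) and the fact that $P_c<I$. By (\ref{eqn.family}) and (\ref{eqn.inside}) we have $\chi(Z_c\cup X_\tau)=c$ for all $\tau\subset[D]$. Hence $X_1<\dots<X_D$ is matched, and we are in case (\ref{cs.done}).

If there is no such tuple then $\cE$ is the union of the sets
\begin{equation*}
\cE_{\omega,c}:=\{(A,X_1,\dots,X_D)\in\cE:\chi(X_\omega)=c\},
\end{equation*}
where $\emptyset\neq\omega\subset[D]$ and $c\in[r]\setminus\Sigma$. There are at most $qr$ of these sets, so we may fix $\omega$ and $c^*\notin\Sigma$ with
\begin{equation*}
\nu_{I,D}(\cE_{\omega,c^*})\geq\frac{\delta^q}{2qr}.
\end{equation*}
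Apply Lemma \ref{lem.cond} to $\cE_{\omega,c^*}$ with $j:=\max\omega$. We obtain an interval $J\subset I$ of height at least $h-D$, and fixed sets $A$, $Q$ and $X_i$ for $i\neq j$ satisfying (\ref{eqn.left}), such that the family $\cB$ of blocks $B\subset J$ with
\begin{equation*}
(A,X_1,\dots,X_{j-1},Q\cup B,X_{j+1},\dots,X_D)\in\cE_{\omega,c^*}
\end{equation*}
has $\mu_J(\cB)\geq\delta^q/(2qr)$. Put
\begin{equation*}
P'_{c^*}:=X_{\omega\setminus\{j\}}\cup Q \quad\text{and}\quad P'_c:=P_c\cup A\cup Q\text{ for }c\in\Sigma.
\end{equation*}
Since $\omega\setminus\{j\}\subset[j-1]$ and $P_c<I$ for $c\in\Sigma$, it follows from (\ref{eqn.left}) that $P'_c<J$ for every $c\in\Sigma\cup\{c^*\}$.

Suppose that $B\in\cB$ and write $X_j:=Q\cup B$. Then $P'_{c^*}\cup B=X_\omega$, which has colour $c^*$. Taking $\tau=\{j\}$ in (\ref{eqn.inside}) shows that $A\cup X_j\in\cA$, and so
\begin{equation*}
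\chi(P'_c\cup B)=\chi(P_c\cup(A\cup X_j))=c\text{ for all }c\in\Sigma.
\end{equation*}
Thus $J$ and the sets $P'_c$ show that $\Sigma\cup\{c^*\}$ is $(h-D,\delta^q/(2qr))$-realised, and we are in case (\ref{cs.more}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.match}]
Take $L:=(2qr)^{2q^r}$. We have $\log_2(2qr)\leq D+r\leq2^{D+r}$, as well as $2D\leq2^D$ and $r+1\leq2^r$. Since $D,r\geq2$ we also have $D+r\leq Dr$, and therefore
\begin{equation*}
\log_2\left(L^{(r+1)D}\right)=2D(r+1)2^{Dr}\log_2(2qr)\leq2^{Dr+2(D+r)}\leq2^{3Dr}.
\end{equation*}
So $[N]$ contains an interval of height $(r+1)D$, and the empty set of colours is $((r+1)D,1)$-realised.

Put $\delta_0:=1$ and $\delta_{i+1}:=\delta_i^q/(2qr)$. For $0\leq i\leq r$ we have
\begin{equation}\label{eqn.L}
2q\delta_i^{-q}\leq\delta_{i+1}^{-1}=(2qr)^{1+q+\dots+q^i}\leq L.
\end{equation}
Suppose that there is no matched block sequence of length $D$. We claim that for each $0\leq i\leq r+1$ some subset of $[r]$ of size $i$ is $((r+1-i)D,\delta_i)$-realised. We have just seen this for $i=0$. If it holds for some $i\leq r$, then $(r+1-i)D\geq D$ and (\ref{eqn.L}) allow us to apply Lemma \ref{lem.it}. Case (\ref{cs.done}) is excluded by our supposition, and case (\ref{cs.more}) gives the claim for $i+1$.

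For $i=r+1$ the claim provides a subset of $[r]$ of size $r+1$. This contradiction proves the theorem.
\end{proof}

We close by noting where the remaining growth comes from. The iteration over the colours contributes only the factor $r$ in the top exponent of (\ref{eqn.rec}). The two exponentials arise because we match every union of a sequence of length $H(m,r)$, although only $2^m-1$ of these unions are used in the end. To obtain a tower of height independent of $m$ along these lines one would need to avoid this.

\begin{thebibliography}{99}

\bibitem{bau}
J.~E. Baumgartner.
A short proof of Hindman's theorem.
\emph{J. Combin. Theory Ser. A}, 17:384--386, 1974.

\bibitem{chapre}
J.~Chapman and S.~Prendiville.
On the Ramsey number of the Brauer configuration.
\emph{Bull. Lond. Math. Soc.}, 52:316--334, 2020.

\bibitem{dodkan}
P.~Dodos and V.~Kanellopoulos.
\emph{Ramsey theory for product spaces}, volume 212 of \emph{Mathematical Surveys and Monographs}.
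American Mathematical Society, 2016.

\bibitem{dodkantyr}
P.~Dodos, V.~Kanellopoulos, and K.~Tyros.
A density version of the Carlson--Simpson theorem.
\emph{J. Eur. Math. Soc.}, 16:2097--2164, 2014. arXiv:1209.4985.

\bibitem{erdrad}
P.~Erd\H{o}s and R.~Rado.
Combinatorial theorems on classifications of subsets of a given set.
\emph{Proc. London Math. Soc. (3)}, 2:417--439, 1952.

\bibitem{freyep}
B.~Frederickson and L.~Yepremyan.
Vector space Ramsey numbers and weakly Sidorenko affine configurations.
arXiv:2308.13489, 2023.

\bibitem{furwei}
H.~Furstenberg and B.~Weiss.
Markov processes and Ramsey theory for trees.
\emph{Combin. Probab. Comput.}, 12:547--563, 2003.

\bibitem{gregle}
R.~E. Greenwood and A.~M. Gleason.
Combinatorial relations and chromatic graphs.
\emph{Canad. J. Math.}, 7:1--7, 1955.

\bibitem{hin}
N.~Hindman.
Finite sums from sequences within cells of a partition of $N$.
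\emph{J. Combin. Theory Ser. A}, 17:1--11, 1974.

\bibitem{mohshe}
S.~Mohsenipour and S.~Shelah.
On finitary Hindman numbers.
\emph{Combinatorica}, 39:1185--1189, 2019. arXiv:1806.04917.

\bibitem{san}
T.~Sanders.
Bootstrapping partition regularity of linear systems.
\emph{Proc. Edinb. Math. Soc. (2)}, 63:630--653, 2020.

\bibitem{sch}
I.~Schur.
\"Uber die Kongruenz $x^m+y^m\equiv z^m \pmod p$.
\emph{Jahresber. Deutsch. Math.-Verein.}, 25:114--117, 1916.

\bibitem{shk}
I.~D. Shkredov.
Fourier analysis in combinatorial number theory.
\emph{Russian Math. Surveys}, 65:513--567, 2010.

\bibitem{sze}
E.~Szemer\'edi.
On sets of integers containing no four elements in arithmetic progression.
\emph{Acta Math. Acad. Sci. Hungar.}, 20:89--104, 1969.

\bibitem{tay}
A.~D. Taylor.
Bounds for the disjoint unions theorem.
\emph{J. Combin. Theory Ser. A}, 30:339--344, 1981.

\bibitem{tow}
H.~Towsner.
A simple proof and some difficult examples for Hindman's theorem.
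\emph{Notre Dame J. Form. Log.}, 53:53--65, 2012.

\bibitem{tyr}
K.~Tyros.
Primitive recursive bounds for the finite version of Gowers' $c_0$ theorem.
\emph{Mathematika}, 61:501--522, 2015. arXiv:1401.8073.

\end{thebibliography}

\end{document}
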